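\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ind}{ind}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hp}[thm]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\M}{\mathbf M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
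\newcommand{\vt}{\vartheta}
\newcommand{\Lh}{\widehat L}

\title{Thomas--Yau Uniqueness for\\ Singular Special Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the Thomas--Yau uniqueness theorem to special Lagrangian integral currents with arbitrary singularities.
Two homologous such currents which are limits of isomorphic nonzero objects of the Fukaya category coincide as soon as one of them is irreducible.
This answers in the irreducible case a question of Li \cite{Li2}.
It follows from a sharp bound for $HF^0$ by the multiplicities of the common components.
We show also that embedded minimal Lagrangians in negative K\"ahler--Einstein manifolds are unique in their isomorphism classes, as Joyce \cite{Jc} expected, without the grading hypotheses of Imagi \cite{Im}.
\end{abstract}

\section{Introduction}
Imagi \cite[Theorem 1.1]{Im}, extending Thomas and Yau \cite[Theorem 4.3]{TY}, proves that two smooth closed special Lagrangians with connected domains coincide if they are isomorphic in the cohomology Fukaya category $H\cF(X).$
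The purpose of this paper is to remove the smoothness hypothesis from both of them.

A {\it special Lagrangian cycle} is a nonzero compactly supported special Lagrangian integral current without boundary.
It is {\it irreducible} if it is not the sum of two such cycles of the same phase.
Every special Lagrangian cycle $T$ is uniquely a finite sum $\sum_Am_A(T)A$ of irreducible ones.
A sequence of objects of $H\cF(X)$ {\it converges} to $T$ if the underlying Lagrangians stay in a compact set and converge to $T$ as currents, while their angles converge in measure to the phase of $T;$ see Definition \ref{conv}.
Here is the main theorem, of which Theorem \ref{schur} and Corollary \ref{uniq} are fuller versions.

\begin{thm}\label{main}
Let $X$ be a K\"ahler manifold, compact or convex at infinity, with a holomorphic volume form.
Let $\bb_1^i,\bb_2^i$ be sequences of objects of $H\cF(X)$ converging to special Lagrangian cycles $T_1,T_2.$
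\begin{itemize}
\item[\bf(i)] If $T_1,T_2$ have the same phase, then for all large $i$
\[\dim HF^0(\bb_1^i,\bb_2^i)\le\sum_Am_A(T_1)\,m_A(T_2).\]
\item[\bf(ii)] Suppose that $\bb_1^i\cong\bb_2^i\ne0$ for every $i$ and that $T_1,T_2$ are homologous.
If one of $T_1,T_2$ is irreducible, then $T_1=T_2.$
\end{itemize}
\end{thm}

\begin{rem}
{\bf(i)}
The closest earlier result is Li's strong-weak uniqueness theorem \cite[Corollary 1.4]{Li2}.
There one limit may be singular, but the other is a submanifold approached in the $C^2$ topology, and the approximating Lagrangians are uniformly almost calibrated.
Li asks whether both limits may be singular \cite[Question 4]{Li2}; see also \cite[Conjecture 5.24]{Li1}.
Theorem \ref{main} (ii) shows that they may, provided one is irreducible.
We assume nothing about the singularities and no pointwise bound on the angles, and the isomorphism class may vary with $i.$

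Corollary \ref{uniq} contains both Li's strong-weak theorem and \cite[Theorem 1.1]{Im}, and covers some cases in which both cycles are reducible.
We do not settle Li's question for two arbitrary reducible cycles.

{\bf(ii)}
Theorem \ref{main} (i) is a Schur lemma: irreducible cycles behave as the stable objects should in Joyce's conjectures \cite{Jc}.
Equality holds for direct sums of copies of one rank-one object on a connected embedded special Lagrangian.
For two distinct smooth special Lagrangians the vanishing of $HF^0$ is in \cite{Im,AI,Li2}.

{\bf(iii)}
In Theorem \ref{main} (ii), that the objects are nonzero and the cycles homologous is normally deduced from the open-closed map; see \cite[\S3.8]{FOOO}, \cite{AFOOO} and \cite[\S1]{Li2}.
We keep these two conditions as hypotheses, so that the proof uses nothing about Floer cohomology except its generators and its Hamiltonian invariance.
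\end{rem}

The second theorem concerns smooth minimal Lagrangians.
Theorem \ref{KE} is a version of it for immersed and $J$-minimal Lagrangians.

\begin{thm}\label{mainKE}
Let $X$ be a compact K\"ahler--Einstein manifold of nonpositive scalar curvature.
If two closed embedded minimal Lagrangians underlie isomorphic objects of the $\Z_2$-graded category $H\cF(X),$ then they are equal.
\end{thm}

\begin{rem}
In the negative case Joyce \cite[\S4.2]{Jc} expects minimal Lagrangians to be unique in their isomorphism classes.
Imagi \cite[Theorem 1.3]{Im} proves this when $X$ and the two Lagrangians are $\Z_k$-graded with $k\ge\dim_\C X$ and the two gradings agree at every intersection point.
Theorem \ref{mainKE} needs neither condition.
Imagi's theorem applies also in positive curvature, about which we say nothing.
\end{rem}

In low dimensions no Floer-theoretic hypothesis remains:

\begin{cor}\label{low}
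Let $X$ be a compact negative K\"ahler--Einstein manifold of complex dimension $2$ or $3.$
Then a Hamiltonian isotopy class of closed orientable embedded Lagrangians in $X$ has at most one minimal member.
\end{cor}

As in \cite{TY,IJO,Im} we remove intersection points of degree $0$ by a Hamiltonian perturbation.
Two ideas come from Li \cite[\S\S2.1--2.2]{Li2}: a subharmonic Hamiltonian raises the Lagrangian angle, and a further random perturbation avoids sets of small volume.
The latter goes back to Arnold \cite{Ar} and is related to the Lagrangian tomographs of \cite{CGG}.
Li finds his Hamiltonian by solving a Poisson equation on one of the Lagrangians, which is the main reason he needs it to be regular.
We construct instead a function on $X$ which raises the angle of {\it every} Lagrangian plane over a given compact $\cH^n$-null set.
By Almgren's theorem this applies to the singular set of $T_1+T_2.$
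We show then that the average number of intersection points of each degree is continuous under weak convergence of both Lagrangians, so that it is enough to count the intersections of the limits.
For Theorem \ref{mainKE} we use real-valued degrees, which in nonpositive curvature filter the Fukaya category.

Real degrees are introduced in \S\ref{sec:gr} and special Lagrangian cycles in \S\ref{sec:cyc}.
In \S\ref{sec:HF} we turn information about intersection points into information about Floer cohomology.
The Hamiltonians are constructed in \S\ref{sec:Ham}, which uses no Floer theory.
In \S\ref{sec:con} we deduce the theorems, together with a closeness result free of regularity bounds and an application to mean curvature flow.

\section{Real Gradings}\label{sec:gr}
Throughout the paper $(X,\omega,J)$ is a K\"ahler manifold of complex dimension $n\ge2,$ with metric $g=\omega(\cdot,J\cdot)$ and Levi-Civita connection $\nabla.$
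Hamiltonians $H$ are smooth and compactly supported, and $\phi^H_t$ is the flow of $J\nabla H.$
We write $L$ for a Lagrangian immersion $\iota:\Lh\to X$ and also for its image.
It is {\it closed} if $\Lh$ is a closed manifold, and {\it generic} if its only self-intersections are transverse double points.

\begin{dfn}
Let $\lambda\in\R.$
A {\it $\lambda$-structure} on $X$ is a Hermitian metric on $K_X^{-1}=\bigwedge^n_\C TX$ together with a unitary connection $D$ of curvature $-i\lambda\omega.$
A Lagrangian plane $P\subset T_xX$ determines a real line $\bigwedge^n_\R P\subset K_X^{-1}|_x,$ whose unit vectors we denote by $\pm\xi_P.$
The {\it Maslov form} of an immersed Lagrangian $L$ is the real $1$-form $a_L$ on $\Lh$ with $D\xi_{TL}=ia_L\otimes\xi_{TL}.$
We call $L$ {\it Maslov-zero} if $a_L=0.$
A {\it grading} of $L$ is a function $\theta:\Lh\to\R$ with $d\theta=a_L.$

A {\it graded plane} is a Lagrangian plane $P$ together with a real number $\theta(P).$
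Let $P_1,P_2\subset T_xX$ be transverse graded planes.
In a suitable unitary basis $P_1=\R^n$ and $P_2=e^{i\alpha_1}\R\oplus\dots\oplus e^{i\alpha_n}\R$ with $\alpha_j\in(0,\pi).$
The {\it degree} of the pair is
\[\mu(P_1,P_2):=\frac1\pi\Bigl(\sum_j\alpha_j+\theta(P_1)-\theta(P_2)\Bigr)\in\R.\]
\end{dfn}

We have $\xi_{P_2}=\pm e^{i\sum\alpha_j}\xi_{P_1},$ $\mu(P_2,P_1)=n-\mu(P_1,P_2)$ and
\begin{equation}\label{mu}
\frac{\theta(P_1)-\theta(P_2)}\pi<\mu(P_1,P_2)<n+\frac{\theta(P_1)-\theta(P_2)}\pi.
\end{equation}

\begin{exam}
{\bf(i)}
A holomorphic volume form $\Omega$ trivializes $K_X^{-1}$ and so defines a $0$-structure.
We call this the {\it Calabi--Yau case}; the metric $g$ need not be Ricci-flat.
In this case we allow only those graded planes for which $\Omega(\xi_P)=\pm e^{i\theta(P)},$ and orient them so that the sign is $+.$
All degrees are then integers.

{\bf(ii)}
If $g$ has Ricci form $\lambda\omega,$ then $g$ and $\nabla$ define a $\lambda$-structure.
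Its Maslov-zero Lagrangians are the minimal ones \cite{Oh}.

{\bf(iii)}
If $-\omega$ is the Ricci form of a second K\"ahler metric, that metric defines a $(-1)$-structure.
Its Maslov-zero Lagrangians are the $J$-minimal ones of Lotay and Pacini \cite{LP}.
\end{exam}

The first variation of the Lagrangian angle is well known.
What matters to us is that it makes sense for a single plane:

\begin{lem}\label{var}
Given a $\lambda$-structure, there is a vector field $W$ on $X$ for which the following holds.
For a function $H$ and a Lagrangian plane $P$ put
\[\cD H(P):=\tr_P\nabla^2H+dH(W).\]
Then along $P_t:=d\phi^H_t(P)$ we have $D_t\xi_{P_t}=i\,\cD H(P_t)\,\xi_{P_t}.$
Moreover the rule
\begin{equation}\label{dtheta}
\frac d{dt}\theta(P_t)=\cD H(P_t)+\lambda H
\end{equation}
defines an action of $\phi_t^H$ on graded planes which preserves degrees and takes graded Lagrangians to graded Lagrangians.
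\end{lem}
\begin{proof}
On $K_X^{-1}$ write $D=\nabla+\gamma$ with $\gamma$ a complex $1$-form, and define $W$ by $g(v,W)=\operatorname{Im}\gamma(Jv).$
It suffices to compute at $t=0.$
Let $e_1,\dots,e_n$ be an orthonormal basis of $P$ and carry it by $d\phi^H_t.$
Then $\nabla_te_j=J\nabla_{e_j}\nabla H,$ so $\eta:=e_1\wedge\dots\wedge e_n\in K_X^{-1}$ satisfies $D_t\eta=c\eta$ with
\[\operatorname{Im}c=\sum_jg(\nabla_te_j,Je_j)+\operatorname{Im}\gamma(J\nabla H)=\cD H(P).\]
Normalizing $\eta$ to unit length removes $\operatorname{Re}c,$ which proves the first formula.

For two transverse planes this formula gives $\frac d{dt}\sum\alpha_j=\cD H(P_2)-\cD H(P_1),$ so their degree is constant.
Finally let $\iota_t:=\phi^H_t\circ\iota$ have Maslov form $a_t.$
On $\R\times\Lh$ we have $D\xi=i(a_t+\cD H\,dt)\otimes\xi,$ and $\omega$ pulls back to $-dt\wedge dH.$
The curvature condition reads $d(a_t+\cD H\,dt)=\lambda\,dt\wedge dH,$ that is, $\partial_ta_t=d(\cD H+\lambda H).$
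So \eqref{dtheta} preserves the equation $d\theta=a_t.$
\end{proof}

For a function $F$ of one variable we have the chain rule
\begin{equation}\label{chain}
\cD(F\circ u)(P)=F'(u)\,\cD u(P)+F''(u)\,\bigl|du|_P\bigr|^2.
\end{equation}
We shall need also the degree of two nearby planes:

\begin{lem}\label{graph}
In the Calabi--Yau case let $P_1=\{e+JSe:e\in P_2\},$ where $S$ is an invertible symmetric endomorphism of $P_2$ with eigenvalues $s_j.$
If $\sum|s_j|<\pi/2$ and $|\theta(P_1)-\theta(P_2)|<\pi/2,$ then $\mu(P_1,P_2)$ is the number $p$ of positive eigenvalues of $S.$
\end{lem}
\begin{proof}
We have $\sum\alpha_j=p\pi-\sum\arctan s_j.$
So the integer $\mu(P_1,P_2)$ differs from $p$ by less than $1.$
\end{proof}

\section{Special Lagrangian Cycles}\label{sec:cyc}
In this section we are in the Calabi--Yau case.
Volumes and the mass $\M$ are measured in the metric $\tilde g,$ conformal to $g,$ for which $\Omega|_P=e^{i\theta(P)}\vol_P$ on every graded plane.
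For $\vt\in\R$ the form $\varphi_\vt:=\operatorname{Re}(e^{-i\vt}\Omega)$ is a calibration for $\tilde g,$ and the planes it calibrates are the Lagrangian planes which can be graded by $\vt$ \cite{HL}.

\begin{dfn}
A {\it special Lagrangian cycle of phase $\vt\in\R$} is a nonzero compactly supported integral $n$-current $T$ with $\partial T=0$ and $T(\varphi_\vt)=\M(T).$
The number $\vt$ is part of the data.
We call $T$ {\it irreducible} if it is not the sum of two special Lagrangian cycles of phase $\vt.$
We denote by $\Reg T$ the set of points of $\spt T$ near which $\spt T$ is a smooth $n$-dimensional submanifold, and put $\Sing T:=\spt T\setminus\Reg T.$
\end{dfn}

A sum of cycles of phase $\vt$ is again one, and no cancellation occurs: the mass measures add up.
Being calibrated, these cycles are area-minimizing.
So we can use the following theorem of Almgren \cite{Alm}; see also De Lellis and Spadaro \cite{DS}.

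\begin{thm}\label{Almgren}
The singular set of an $n$-dimensional area-minimizing integral current without boundary in a smooth Riemannian manifold has Hausdorff dimension at most $n-2.$
\end{thm}

It has the following standard consequence:

\begin{lem}\label{dec}
Let $T$ be a special Lagrangian cycle of phase $\vt.$
Then $\Reg T$ has finitely many connected components $A_j,$ and each of them, oriented by $\varphi_\vt,$ defines an irreducible cycle $[A_j].$
Every special Lagrangian cycle of phase $\vt$ supported in $\spt T$ equals $\sum m_j[A_j]$ for unique integers $m_j\ge0.$
\end{lem}
\begin{proof}
The submanifold $A_j$ has finite volume and is closed in $X\setminus\Sing T.$
So $\partial[A_j]$ is a flat $(n-1)$-chain supported in the $\cH^{n-1}$-null set $\Sing T,$ and it vanishes by \cite[4.1.20]{Fed}.
Thus $[A_j]$ is a special Lagrangian cycle.
The monotonicity formula bounds its mass from below independently of $j,$ so there are finitely many $A_j.$
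An integral cycle supported in $\spt T$ has no mass on $\Sing T,$ and has constant integer multiplicity on each $A_j$ by the constancy theorem \cite[4.1.31]{Fed}.
If it is calibrated by $\varphi_\vt,$ the multiplicities are nonnegative.
This proves the last assertion, which implies that $[A_j]$ is irreducible.
\end{proof}

Hence $T=\sum_Am_A(T)A$ uniquely, where $A$ runs over the irreducible cycles of phase $\vt.$
For two cycles of the same phase we put
\[\langle T_1,T_2\rangle:=\sum_Am_A(T_1)\,m_A(T_2).\]

\begin{exam}\label{imm}
A cycle is irreducible exactly when its regular set is connected and has multiplicity one.
A singular example is a cuspidal fibre of an elliptic K3 surface, after hyperK\"ahler rotation.

If $\iota:\Lh\to X$ is a closed special Lagrangian immersion with $\Lh$ connected, then $T=\iota_*[\Lh]$ is a multiple of an irreducible cycle.
Indeed the closed $\cH^{n-1}$-null set $\iota^{-1}(\Sing T)$ does not disconnect $\Lh,$ so $\Reg T$ is connected.
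\end{exam}

We come now to the notion of convergence.

\begin{dfn}\label{conv}
A {\it weighted Lagrangian} is a graded immersed Lagrangian $L,$ not necessarily closed but with relatively compact image, together with a locally constant function $w:\Lh\to\Z_{>0}$ of finite integral.
It defines a current $[L]:=\iota_*(w[\Lh]).$
It defines also a finite measure $\nu_L$ on the space $\cG$ of graded planes, the image of $w\,d\vol$ under the tangent plane map.
We regard a special Lagrangian cycle $T$ of phase $\vt$ as the weighted Lagrangian $\Reg T,$ graded by $\vt$ and weighted by its multiplicity.
Put
\[e_\vt(L):=\int_\cG\min\{1,|\theta-\vt|\}\,d\nu_L.\]
A sequence of closed weighted Lagrangians $L^i$ {\it converges} to $T$ if the $L^i$ lie in a fixed compact set, $[L^i]\to T$ weakly as currents and $e_\vt(L^i)\to0.$
\end{dfn}

Since $\varphi_\vt|_L=\cos(\theta-\vt)\vol_L,$ for every function $f\in C^\infty_c(X)$ we have
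\begin{equation}\label{cos}
\Bigl|\int f\,d\nu_L-[L](f\varphi_\vt)\Bigr|\le2\sup|f|\;e_\vt(L).
\end{equation}
Limits exist with no control on curvature or topology:

\begin{lem}\label{cpt}
Let $X$ be compact.
Let $L^i$ be closed weighted Lagrangians with $e_\vt(L^i)\to0,$ all in one homology class on which $\Omega$ has nonzero integral.
Then a subsequence converges, also in the flat norm, to a special Lagrangian cycle of phase $\vt.$
\end{lem}
\begin{proof}
The number $V:=[L^i](\varphi_\vt)$ is independent of $i,$ and $\M([L^i])\le V+o(1)$ by \eqref{cos}.
By the compactness theorem \cite[4.2.17]{Fed} a subsequence converges in the flat norm to an integral cycle $T.$
We have $T(\Omega)\ne0$ and $\M(T)\le V=T(\varphi_\vt)\le\M(T).$
\end{proof}

The next lemma is a form of Reshetnyak's continuity theorem \cite{Res}.

\begin{lem}\label{meas}
If $L^i$ converges to $T,$ then $\int F\,d\nu_{L^i}\to\int F\,d\nu_T$ for every bounded continuous $F:\cG\to\R.$
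\end{lem}
\begin{proof}
By \eqref{cos} this holds when $F$ depends only on the base point in $X.$
In particular the total masses converge.
Represent a graded plane by its real unit $n$-vector $\vec P$ and its grading, so that $\cG$ is a closed subset of $\bigwedge^n_\R TX\times\R.$
Because the total masses converge, it suffices to treat smooth compactly supported $F$ on the latter space.

Given $\epsilon>0,$ choose a smooth compactly supported $n$-vector field $\zeta$ with $|\zeta|\le1$ and $\int(1-\tilde g(\vec P,\zeta))\,d\nu_T<\epsilon.$
The integral $\int\tilde g(\vec P,\zeta)\,d\nu_{L^i}$ is the value of $[L^i]$ on the $n$-form dual to $\zeta.$
So the same inequality holds for $\nu_{L^i}$ with $i$ large.
Hence $\int|\vec P-\zeta|^2d\nu<2\epsilon$ both for $\nu=\nu_T$ and for these $\nu=\nu_{L^i},$ and therefore
\[\Bigl|\int F(\vec P,\theta)\,d\nu-\int F(\zeta,\vt)\,d\nu\Bigr|\le C\bigl(\sqrt\epsilon+e_\vt(L^i)\bigr)\]
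with $C$ independent of $i$ and $\epsilon.$
The function $F(\zeta,\vt)$ depends only on the base point.
Letting $i\to\infty$ and then $\epsilon\to0$ finishes the proof.
\end{proof}

\section{$HF^*$ Estimates}\label{sec:HF}
We use the Floer theory of Fukaya, Oh, Ohta and Ono \cite{FOOO}, extended to immersions in \cite{AJ,Fuk} and to local systems of higher rank in \cite[\S2]{AI}.
The following is assumed whenever $H\cF(X)$ appears.

\begin{hp}
The manifold $X$ is compact or convex at infinity, and carries a $\lambda$-structure.
Coefficients lie in a Novikov field of characteristic zero, with formal variable $\mathsf T.$
An object $\bb$ consists of a closed generic Lagrangian $L,$ oriented and relatively spin, a local system $E$ of finite positive rank on $\Lh,$ and a bounding cochain.
In the Calabi--Yau case $L$ is graded and $H\cF(X)$ is $\Z$-graded.
Otherwise $H\cF(X)$ is $\Z_2$-graded.
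\end{hp}

We take from this theory two facts; see \cite[\S13]{AJ}, \cite{Fuk} and \cite[\S2]{AI}.
\begin{itemize}
\item[\bf(F1)] If $L_1\cup L_2$ is generic, $HF^*(\bb_1,\bb_2)$ is the cohomology of a complex with one summand $\operatorname{Hom}(E_1|_x,E_2|_x)$ for each $x\in L_1\cap L_2.$
In the Calabi--Yau case this summand has degree $\mu(T_xL_1,T_xL_2).$
\item[\bf(F2)] A Hamiltonian isotopy of $X$ carries every object to an isomorphic object.
\end{itemize}
Our degree convention is that of \cite{Jc,Li2}.

Suppose first that we are in the Calabi--Yau case.
We weight the Lagrangian underlying an object by the rank of its local system, so that Definition \ref{conv} applies to objects.
For weighted Lagrangians $L_1,L_2$ and a set $I\subset\Z,$ let
\[N_I(L_1,L_2):=\sum w_1(x)\,w_2(y),\]
the sum being over those $(x,y)\in\Lh_1\times\Lh_2$ at which $L_1,L_2$ meet transversely with degree in $I.$
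We say that something holds {\it for $\psi$ near $\phi$} if it holds for $\psi=\phi_1^G\circ\phi$ whenever $G$ is small enough in $C^2.$
Such $\psi$ is $C^1$ close to $\phi,$ and by \eqref{dtheta} their actions on graded planes over a compact set are uniformly close.

The following theorem bounds Floer cohomology in terms of the limits alone.

\begin{thm}\label{avg}
Let $\bb_1^i,\bb_2^i$ converge to special Lagrangian cycles $T_1,T_2.$
Let $\phi=\phi^H_t,$ $I\subset\Z$ and $N\in\Z,$ and suppose that $N_I(\psi T_1,T_2)\le N$ for $\psi$ near $\phi.$
Then $\sum_{k\in I}\dim HF^k(\bb_1^i,\bb_2^i)\le N$ for all large $i.$
\end{thm}
\begin{proof}
Let $Z\subset X$ be a compact set containing all the underlying Lagrangians $L_1^i,L_2^i.$
Choose Hamiltonians $G_1,\dots,G_m$ whose differentials span the cotangent space at every point of $\phi(Z).$
For $s\in\R^m$ put $\psi_s:=\phi_1^{s_1G_1+\dots+s_mG_m}\circ\phi.$
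Take a ball $B$ about $0\in\R^m$ so small that $N_I(\psi_sT_1,T_2)\le N$ for $s\in B,$ and that $s\mapsto\psi_s(x)$ is a submersion on $B$ for each $x\in Z.$
Fix $\chi\in C^\infty_c(B)$ with $\chi\ge0$ and $\int\chi\,ds=1.$
We claim that there is a bounded continuous function $\cK$ on $\cG\times\cG$ such that
\begin{equation}\label{crofton}
\int\chi(s)\,N_I(\psi_sL_1,L_2)\,ds=\iint\cK\,d\nu_{L_1}d\nu_{L_2}
\end{equation}
for all weighted Lagrangians $L_1,L_2$ in $Z.$

Near any point of $B\times Z$ we can split the coordinates as $s=(s',s'')$ with $s'\in\R^{2n},$ so that $(s,x)\mapsto(s'',x,\psi_s(x))$ is a diffeomorphism from a neighbourhood $O$ onto an open set $O'\subset\R^{m-2n}\times X\times X.$
Its inverse expresses $s'$ as a smooth function $\sigma(s'',x,y).$
By a partition of unity write $\chi(s),$ on $B\times Z,$ as a finite sum of smooth functions $\chi_l(s,x)\ge0,$ each compactly supported in one such $O.$

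Let $P_1,P_2$ be graded planes at $x$ and $y=\psi_s(x).$
Put $j:=|d\psi_s\vec P_1\wedge\vec P_2|.$
Let $j_I:=j$ if $\psi_sP_1,P_2$ are transverse with degree in $I,$ and $j_I:=0$ otherwise.
The degree is locally constant where $j>0,$ and $0\le j_I\le j.$
So $j_I$ is continuous.

Fix $l$ and $s'',$ and regard $\sigma(s'',\cdot,\cdot)$ as a map from an open subset of $\Lh_1\times\Lh_2$ to $\R^{2n}.$
Its fibre over $s'$ consists of the intersection pairs $(x,y)$ of $\psi_sL_1$ and $L_2$ with $(s,x)\in O.$
Its differential is $(v_1,v_2)\mapsto(\partial_{s'}\psi)^{-1}(v_2-d\psi_sv_1),$ so its Jacobian is $j/|\det\partial_{s'}\psi|.$
Apply the area formula, integrate over $s''$ and sum over $l.$
This gives \eqref{crofton} with
\[\cK(P_1,P_2):=\sum_l\int\frac{\chi_l(s,x)\,j_I(s,P_1,P_2)}{|\det\partial_{s'}\psi_s(x)|}\bigg|_{s'=\sigma(s'',x,y)}ds''.\]
Each integrand, extended by zero outside $O',$ is continuous, bounded and compactly supported in $(s'',x,y).$
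The claim follows.

By Sard's theorem $\psi_sL_1^i\cup L_2^i$ is generic for almost every $s\in B.$
For these $s$ the facts (F1) and (F2) give $\sum_{k\in I}\dim HF^k(\bb_1^i,\bb_2^i)\le N_I(\psi_sL_1^i,L_2^i).$
We integrate this against $\chi.$
Weak convergence of finite measures passes to products, so Lemma \ref{meas} and \eqref{crofton} give
\[\sum_{k\in I}\dim HF^k(\bb_1^i,\bb_2^i)\le\iint\cK\,d\nu_{L_1^i}d\nu_{L_2^i}\longrightarrow\iint\cK\,d\nu_{T_1}d\nu_{T_2}\le N.\]
The left-hand side is an integer, so it is eventually at most $N.$
\end{proof}

The rest of this section is needed only for minimal Lagrangians.
We take any $\lambda$-structure with $\lambda\le0,$ and local systems of rank one.
Consider finitely many closed graded Lagrangians whose union is generic.
For $L\ne L'$ the space $CF(L,L')$ is spanned by the intersection points, and $CF(L,L)$ is spanned by $H^*(\Lh)$ and the ordered double points.
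We give these spaces a {\it real degree}, equal to $k$ on $H^k(\Lh)$ and to $\mu$ on the points.
This is only bookkeeping and does not change the category.
Expand the curved $A_\infty$ operations according to symplectic area as $\fm^k=\sum_{\beta\ge0}\mathsf T^\beta\fm^k_\beta.$
The next lemma is the version with corners of the relation between Maslov index and area \cite{CG}.

\begin{lem}\label{hom}
The operation $\fm^k_\beta$ has real degree $2-k-\lambda\beta/\pi,$ which is at least $2-k.$
\end{lem}
\begin{proof}
Let $u$ be a polygon of area $\beta.$
Count every corner as an input: a corner at which the positively oriented boundary passes from a sheet $P_2$ to a sheet $P_1$ has degree $\mu(P_1,P_2).$
Choose a unit section $\eta$ of $u^*K_X^{-1},$ and on each boundary arc a continuous function $\tilde\theta$ with $\xi=\pm e^{i\tilde\theta}\eta.$
Let $\tilde\mu_j\in\Z$ be the degrees of the corners computed from $\tilde\theta,$ and $\mu_j$ those computed from $\theta.$
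The usual index formula \cite{AJ,FOOO} says that the moduli space containing $u$ has virtual dimension $n-3+\sum(1-\tilde\mu_j).$

Write $D\eta=i\tau\otimes\eta.$
Then $d\tau=-\lambda u^*\omega,$ and $d(\theta-\tilde\theta)=\tau$ along the boundary.
By Stokes' theorem $\pi\sum(\mu_j-\tilde\mu_j)=-\oint\tau=\lambda\beta.$
So the virtual dimension is
\[n-3+\sum(1-\mu_j)+\lambda\beta/\pi.\]
A boundary marked point constrained by a class in $H^d(\Lh)$ adds $1-d,$ and an output of degree $d$ counts as an input of degree $n-d.$
The coefficients of $\fm^k_\beta$ come from dimension zero, whence the formula.
The algebraic steps in the construction of $\fm^k$ preserve this homogeneity, just as they preserve the $\Z$-grading in the Calabi--Yau case.
\end{proof}

We call an object on a graded Lagrangian {\it admissible} if all components of its bounding cochain have real degree at least $1.$
For embedded Lagrangians this is automatic, since bounding cochains have odd degree.
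The same index computation shows that the $A_\infty$ equivalences relating different auxiliary choices have $k$-th terms of real degree at least $1-k.$
So admissibility is independent of these choices, and by Lemma \ref{var} it is preserved by Hamiltonian flows.

Let $d(L,L')$ be the least degree $\mu(T_xL,T_xL')$ of an intersection point $x,$ or $+\infty$ if there is none.

\begin{cor}\label{cycle}
Let $\bb,\bb',\bb''$ be admissible objects on graded Lagrangians $L,L',L''$ whose union is generic.
Suppose that $L$ is graded by $0$ and that
\[d(L,L')+d(L',L'')+d(L'',L)>0.\]
Then the identity of $\bb$ is not a sum of composites $\bb\to\bb'\to\bb''\to\bb$ in $H\cF(X).$
\end{cor}
\begin{proof}
By Lemma \ref{hom} and admissibility, the differential deformed by the bounding cochains raises real degree by at least $1,$ and the deformed product does not lower it.
So a sum of such composites has a representative whose components all have positive real degree.
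By \eqref{mu} the space $CF(L,L)$ lies in real degrees $\ge0,$ so the components of a coboundary have positive real degree too.
But the identity is represented by a cocycle equal to $1\in H^0(\Lh)$ modulo positive powers of $\mathsf T.$
\end{proof}

\section{Hamiltonian Perturbations}\label{sec:Ham}
The geometric content of the paper is the following theorem.

\begin{thm}\label{Ham}
{\bf(i)}
In the Calabi--Yau case let $T_1,T_2$ be special Lagrangian cycles of the same phase $\vt.$
Then there is a Hamiltonian $H$ such that for every sufficiently small $t>0$
\begin{align*}
N_{\{k<0\}}(\psi T_1,T_2)&=0,&N_{\{0\}}(\psi T_1,T_2)&=\langle T_1,T_2\rangle&&\text{for $\psi$ near $\phi^H_t,$}\\
N_{\{k>n\}}(\psi T_1,T_2)&=0,&N_{\{n\}}(\psi T_1,T_2)&=\langle T_1,T_2\rangle&&\text{for $\psi$ near $\phi^H_{-t}.$}
\end{align*}
{\bf(ii)}
Let $X$ have a $\lambda$-structure with $\lambda\le0.$
Let $L_1,L_2$ be closed generic Maslov-zero Lagrangians graded by $0,$ with $\Lh_1$ connected and $L_1\not\subset L_2.$
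Then there are images $L_1',L_2'$ of $L_1,L_2$ under Hamiltonian flows such that $L_1\cup L_1'\cup L_2'$ is generic and
\[d(L_1,L_1')+d(L_1',L_2')+d(L_2',L_1)>0.\]
\end{thm}

The singularities are dealt with by the next lemma.
Its building block is a smoothing of the fundamental solution of the Laplacian on $\R^n,$ regarded as a radial function on $X.$
That this function is subharmonic along all $n$-planes in Euclidean space is classical.
It underlies the monotonicity formula and the potential theory of Harvey and Lawson \cite{HL2}.

\begin{lem}\label{barrier}
Let $\Sigma\subset X$ be compact with $\cH^n(\Sigma)=0.$
Then there is a Hamiltonian $H_0$ with $\cD H_0(P)>0$ for every Lagrangian plane $P$ at every point of $\Sigma.$
\end{lem}
\begin{proof}
For $z\in\Sigma$ let $r$ be the $g$-distance from $z$ and put $u:=r^2/2.$
We have $\nabla^2u=g+O(r^2)$ and $|du|=r.$
So there are $C,r_0>0,$ independent of $z,$ such that the ball $\{r\le2r_0\}$ is compact, $u$ is smooth on it and $\cD u\ge n-Cr$ there.
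We may suppose that $6Cr_0\le n.$

Let $0<\delta\le r_0$ and put $R:=\sqrt{2u+\delta^2},$ so that $r\le R\le3r_0.$
Define $F$ by
\[F'(u)=(\delta/R)^ne^{CR},\qquad F(r_0^2/2)=0.\]
Then $F''=-F'\cdot(n-CR)/R^2<0.$
By \eqref{chain}, on every Lagrangian plane
\[\cD(F\circ u)\ge F'\cdot\Bigl(n-Cr-(n-CR)\frac{r^2}{R^2}\Bigr)
\ge F'\cdot(n-CR)\frac{\delta^2}{R^2}\ge\frac n2\Bigl(\frac\delta R\Bigr)^{n+2}.\]
This is positive, and where $r<\delta$ it is at least $c_0:=n\,2^{-(n+4)/2}.$
Where $r_0\le r\le2r_0$ the functions $F,F',F''$ are $O(\delta^n).$
Multiply $F\circ u$ by a fixed cut-off function of $r,$ equal to $1$ on $[0,r_0]$ and supported in $[0,2r_0).$
We obtain a Hamiltonian $h_{z,\delta}$ with
\[\cD h_{z,\delta}\ge c_0\ \text{ over }B_\delta(z),\qquad\cD h_{z,\delta}\ge-C_1\delta^n\ \text{ over }X,\]
where $C_1>0$ is independent of $z$ and $\delta.$

Since $\Sigma$ is compact and $\cH^n$-null, it is covered by finitely many balls $B_{\delta_l}(z_l)$ with $z_l\in\Sigma,$ $\delta_l\le r_0$ and $\sum\delta_l^n<c_0/C_1.$
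Take $H_0:=\sum h_{z_l,\delta_l}.$
\end{proof}

The proof of Theorem \ref{Ham} has three steps.
The Morse function with a single maximum in the first step is in the spirit of Thomas and Yau's original argument \cite{TY}.

\begin{proof}[Step 1: construction of $H$ for {\rm(i)}]
Put $T:=T_1+T_2$ and $\Sigma:=\Sing T.$
Note that $\Sigma$ includes the points at which different components of $T_1,T_2$ touch each other.
By Theorem \ref{Almgren} we can apply Lemma \ref{barrier} to $\Sigma.$
This gives $H_0$ and an open set $U\supset\Sigma$ over which $\cD H_0>0$ on all Lagrangian planes.

By Lemma \ref{dec} both $T_1$ and $T_2$ are sums of the components of $\Reg T.$
Call a component $A$ {\it common} if it occurs in both.
Every point of $\spt T_1\cap\spt T_2$ lies in $\Sigma$ or in a common component.

Let $A$ be common.
Since $\overline A\subset A\cup\Sigma,$ the set $A\setminus U$ is compact.
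Choose a nonempty compact connected $n$-dimensional submanifold $Q\subset A,$ with smooth and possibly empty boundary, whose interior $Q^\circ$ contains $A\setminus U.$
Choose a Morse function $f:Q\to[0,\infty)$ with $f^{-1}(0)=\partial Q,$ with no critical point on $\partial Q$ and with exactly one local maximum.
This is possible because $Q$ is connected \cite[Theorem 8.1]{Mil}.
Take disjoint closed balls $B_q\subset Q^\circ$ centred at the critical points $q.$

For $a>0$ define $h_A:=e^{-a/f}$ on $Q^\circ$ and $h_A:=0$ on the rest of $A.$
This is smooth, and in $Q^\circ$ it has the same critical points and Morse indices as $f.$
Let $\cL h:=\Delta_Ah+dh(W^\top),$ where $\Delta_A$ is the trace of the Hessian of $(A,g|_A)$ and $W^\top$ is the tangential part of $W.$
On $Q^\circ$
\[\cL h_A=af^{-4}h_A\bigl((a-2f)|df|^2+f^2\cL f\bigr).\]
On the compact set $Q\setminus\bigcup B_q^\circ$ the function $|df|$ has a positive lower bound.
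So we can fix $a$ so large that $\cL h_A>0$ on $Q^\circ\setminus\bigcup B_q^\circ.$
On $A\setminus Q^\circ$ we have $\cL h_A=0.$

Extend $h_A$ to $X$ by pulling it back to a thin normal tube and cutting it off in the normal direction.
The support of the extension meets $\spt T$ only in $Q,$ and its gradient along $A$ is tangent to $A.$
Hence $\cD h_A(T_xA)=\cL h_A(x)$ for $x\in A.$
Put
\[H:=H_0+M\sum_{A\text{ common}}h_A.\]
We claim that for $M$ large:
\begin{itemize}
\item[\bf(a)] $\cD H>0$ on every Lagrangian plane over $\Sigma,$ and on $T_xA$ whenever $A$ is common and $x\in A\setminus\bigcup B_q^\circ;$
\item[\bf(b)] $H|_A$ has exactly one critical point in each $B_q,$ which is interior, nondegenerate and of the same Morse index $\ind q$ as $q.$
\end{itemize}
Near $\Sigma$ we have $H=H_0.$
At the points $x\in U$ occurring in (a) we have $\cD H(T_xA)\ge\cD H_0(T_xA)>0.$
The remaining points $x$ form a compact set on which $\cL h_A>0,$ so (a) holds for large $M.$
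Property (b) holds because $H/M\to h_A$ in $C^2(B_q)$ as $M\to\infty.$
\end{proof}

\begin{proof}[Step 2: proof of {\rm(i)}]
Let $Y$ be the compact set obtained from $\spt T_2$ by removing all the $B_q^\circ,$ for all common $A.$
We treat first the intersection points in $Y.$

Let $\Gamma\subset\cG$ be the closure of the set of graded tangent planes of $\Reg T_1.$
It is compact, $\theta=\vt$ on it, and over a point $x$ of a common component $A$ it contains only $T_xA.$
By (a) we have $\cD H>0$ on the compact set $\Gamma|_Y$ of those planes of $\Gamma$ which are based in $Y.$
Suppose that $P\in\Gamma$ and that $\phi^H_tP$ is based in $Y.$
By compactness, if $|t|$ is small then $P$ is close to $\Gamma|_Y,$ uniformly in $P.$
So $\cD H(\phi_s^HP)>0$ for all $s$ between $0$ and $t.$
By \eqref{dtheta} it follows that for small $t\ne0$ the compact set $\phi^H_t\Gamma$ is disjoint from the closed set
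\[\{P\in\cG:P\text{ is based in }Y,\ t\,(\theta(P)-\vt)\le0\}.\]
The same is then true of $\psi\Gamma$ for $\psi$ near $\phi^H_t.$
By \eqref{mu}, every transverse intersection point of $\psi T_1$ and $T_2$ in $Y$ has degree $>0$ if $t>0,$ and degree $<n$ if $t<0.$

Consider next a ball $B_q\subset A.$
Near it $\spt T_1$ and $\spt T_2$ both coincide with $A.$
The normal part of $J\nabla H$ along $A$ is $J\nabla(H|_A).$
So for small $t$ the set $\phi^H_t(\spt T_1)$ is, near $B_q,$ the normal graph over $A$ of $Jv_t,$ where $v_t$ is a tangent vector field and $v_t/t\to\nabla(H|_A)$ in $C^1$ as $t\to0.$
By (b), for small $t\ne0$ the field $v_t$ has exactly one zero in $B_q,$ which is interior and nondegenerate.
The tangent plane to the graph there is $\{e+JSe\}$ with $S=\nabla v_t.$
This $S$ is symmetric because the plane is Lagrangian, and $S/t$ tends to the Hessian of $H|_A$ at its critical point.
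By Lemma \ref{graph} the intersection point has degree $n-\ind q$ if $t>0,$ and $\ind q$ if $t<0.$
All this persists for $\psi$ near $\phi^H_t.$

The weight of this intersection point is $m_{[A]}(T_1)\,m_{[A]}(T_2).$
Each common $A$ has exactly one $q$ with $\ind q=n,$ and (i) follows.
\end{proof}

\begin{proof}[Step 3: proof of {\rm(ii)}]
Let $\iota:\Lh_1\to X$ be the immersion.
Choose a closed ball $B\subset\Lh_1$ whose image avoids $L_2$ and the double points of $L_1.$
As $\Lh_1$ is connected and $n\ge2,$ its diffeomorphisms act transitively on ordered tuples of distinct points.
So there is a Morse function on $\Lh_1$ whose critical points all lie in $B^\circ$ and which takes the same value at the two preimages of each double point.
The double points being transverse, this function is $\iota^*f$ for some $f\in C^\infty(X).$
We can arrange that $df=0$ at the images of the critical points.

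Let $H$ be a Hamiltonian equal to $e^{af}$ near $L_1.$
On the tangent planes of $L_1,$ by \eqref{chain},
\[\cD H+\lambda H=H\bigl(a^2|d\iota^*f|^2+a\,\cD f+\lambda\bigr).\]
Fix $a>0$ so large that this is at least $2c$ on $\Lh_1\setminus B^\circ$ for some $c>0.$
Put $L_1':=\phi^H_tL_1$ with $t>0$ small.
Then $\phi_t^H\iota(B)$ avoids $L_2,$ and outside $B$ the grading of $L_1'$ is at least $ct$ by \eqref{dtheta}.

We show that $d(L_1,L_1')\ge0.$
For small $t$ an intersection pair of $L_1,L_1'$ lies near an ordered double point or near the diagonal of $\Lh_1\times\Lh_1.$
In the former case it is transverse and its degree is close to that of the double point, which is positive by \eqref{mu}.
In the latter case the graph description of Step 2 shows that there is exactly one such pair near each critical point $q$ of $\iota^*f,$ that it is transverse, and that there are no others.
In particular $L_1\cup L_1'$ is generic.
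The flow fixes $\iota(q),$ so the pair near $q$ is $(q,q).$
Let $P_s:=d\phi_s^H(T_qL_1)$ and $\sigma:=\int_0^t\cD H(P_s)\,ds.$
By Lemma \ref{var} we have $\xi_{P_t}=\pm e^{i\sigma}\xi_{P_0}$ and $\theta(P_t)=\sigma+\lambda tH(q).$
Hence
\[\pi\mu(P_0,P_t)=\Bigl(\sum\alpha_j-\sigma\Bigr)-\lambda tH(q),\qquad\sum\alpha_j-\sigma\in\pi\Z.\]
Since $\sum\alpha_j>0$ and $|\sigma|<\pi,$ the bracket is nonnegative.
So is $-\lambda tH(q),$ because $\lambda\le0$ and $H(q)>0.$
Thus $d(L_1,L_1')\ge0.$

Now fix $t.$
By Sard's theorem, as in the proof of Theorem \ref{avg}, there is a small Hamiltonian perturbation $L_2'$ of $L_2$ with $L_1\cup L_1'\cup L_2'$ generic.
We take it so small that it avoids $\phi_t^H\iota(B)$ and has grading less than $ct/3$ in absolute value.
By \eqref{mu} we have $\pi d(L_1',L_2')>2ct/3$ and $\pi d(L_2',L_1)>-ct/3.$
Adding the three inequalities proves (ii).
\end{proof}

\section{Conclusions}\label{sec:con}
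We start with the Calabi--Yau case.
The first result contains Theorem \ref{main} (i).

\begin{thm}\label{schur}
Let $\bb_1^i,\bb_2^i$ converge to special Lagrangian cycles $T_1,T_2$ of phases $\vt_1,\vt_2.$
Then the following hold for all large $i.$
\begin{itemize}
\item[\bf(i)] If $\vt_1>\vt_2,$ then $HF^k(\bb_1^i,\bb_2^i)=0$ for $k\le0.$
\item[\bf(ii)] If $\vt_1=\vt_2,$ then $HF^k(\bb_1^i,\bb_2^i)=0$ for $k\notin[0,n],$ and
\[\dim HF^k(\bb_1^i,\bb_2^i)\le\langle T_1,T_2\rangle\quad\text{for }k=0,n.\]
\end{itemize}
\end{thm}
\begin{proof}
In case (i), for $\psi$ near the identity the grading of $\psi T_1$ exceeds $\vt_2$ everywhere.
So $N_{\{k\le0\}}(\psi T_1,T_2)=0$ by \eqref{mu}, and Theorem \ref{avg} applies.
In case (ii) we apply Theorem \ref{avg} to each of the four counts in Theorem \ref{Ham} (i).
\end{proof}

The next contains Theorem \ref{main} (ii).

\begin{cor}\label{uniq}
In Theorem \ref{schur} suppose that $\bb_1^i\cong\bb_2^i\ne0$ for every $i.$
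\begin{itemize}
\item[\bf(i)] We have $\vt_1=\vt_2,$ and $T_1,T_2$ share an irreducible component.
In particular, if each is a multiple of an irreducible cycle then $\spt T_1=\spt T_2.$
\item[\bf(ii)] Suppose also that $T_1,T_2$ are homologous over $\R.$
Then $T_1=T_2$ in each of the following cases:
\begin{itemize}
\item[\bf(a)] one of $T_1,T_2$ is irreducible;
\item[\bf(b)] each of $T_1,T_2$ is a multiple of an irreducible cycle;
\item[\bf(c)] $T_1=\sum m_jA_j$ with the $A_j$ distinct and irreducible, and $\bb_1^i\cong\bigoplus_j(\bc_j^i)^{\oplus m_j}$ for nonzero objects $\bc_j^i$ converging to $A_j.$
\end{itemize}
\end{itemize}
\end{cor}
\begin{proof}
Both $HF^0(\bb_1^i,\bb_2^i)$ and $HF^0(\bb_2^i,\bb_1^i)$ are nonzero.
So Theorem \ref{schur} gives first $\vt_1=\vt_2$ and then $\langle T_1,T_2\rangle>0.$
This proves (i).

For (ii) we show that, after exchanging $T_1,T_2$ if necessary, $m_A(T_2)\ge m_A(T_1)$ for every $A.$
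In cases (a) and (b) this is immediate from (i).
In case (c), for large $i,$
\[m_j\le\dim HF^0(\bc_j^i,\bb_1^i)=\dim HF^0(\bc_j^i,\bb_2^i)\le\langle A_j,T_2\rangle=m_{A_j}(T_2).\]
Thus $T_2-T_1$ is calibrated by $\varphi_{\vt_1}.$
It is null-homologous, so its mass is $(T_2-T_1)(\varphi_{\vt_1})=0.$
\end{proof}

\begin{rem}
In \cite[Theorem 1.1]{Im} the objects lie on arbitrarily small perturbations of two closed immersed special Lagrangians with connected domains.
They are nonzero by \cite[Corollary 4.7]{Im}.
So by Example \ref{imm} that theorem is a case of Corollary \ref{uniq} (i).
Li's \cite[Corollary 1.4]{Li2} is a case of (ii)(a), the smooth connected limit being irreducible.
\end{rem}

Irreducibility is often forced by the periods of $\Omega.$
We obtain then a closeness statement in which neither Lagrangian obeys a regularity bound.
It is a qualitative answer, for these homology classes, to \cite[Question 3]{Li2}; unlike Li we get no rate.

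\begin{cor}
Let $X$ be compact and let $\alpha\in H_n(X,\Z)$ satisfy $\int_\alpha\Omega=Ve^{i\vt}$ with $V>0.$
Suppose that no class in $H_n(X,\Z)$ has period $V'e^{i\vt}$ with $0<V'<V.$
Then for every $\epsilon>0$ there is $\delta>0$ with the following property.
If $\bb_1,\bb_2$ are objects with $HF^0(\bb_1,\bb_2)\ne0$ whose weighted Lagrangians $L_1,L_2$ lie in the class $\alpha$ and satisfy $e_\vt(L_1),e_\vt(L_2)<\delta,$ then $[L_1]-[L_2]$ has flat norm less than $\epsilon.$
\end{cor}
\begin{proof}
Otherwise take counterexamples with $\delta\to0.$
By Lemma \ref{cpt} a subsequence converges to two cycles $T_1\ne T_2$ of phase $\vt$ and mass $V.$
By the hypothesis on periods both are irreducible, so $\langle T_1,T_2\rangle=0.$
This contradicts Theorem \ref{schur} (ii).
\end{proof}

We get also the uniqueness of irreducible limits of mean curvature flow, however singular they are:

\begin{cor}
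Let $X$ be compact with $\Omega$ parallel.
Let $(L_t)_{t\ge0}$ be a mean curvature flow of closed embedded graded Lagrangians, and let $L_0$ underlie a nonzero object of rank one.
If $L_{t_i}$ converges to an irreducible special Lagrangian cycle $T$ for one sequence $t_i\to\infty,$ then $L_t$ converges to $T$ as $t\to\infty.$
\end{cor}
\begin{proof}
The velocity of the flow is $J\nabla\theta,$ and $\partial_t\theta=\Delta\theta$ \cite{TY}.
So the $L_t$ are Hamiltonian isotopic and by (F2) underlie isomorphic objects.
Let $\vt$ be the phase of $T.$
The volume form decreases along the flow, so $\int_{L_t}(\theta-\vt)^2$ is nonincreasing.
By the maximum principle $\theta$ is bounded, so this integral tends to $0$ along $t_i.$
Hence $e_\vt(L_t)\to0$ as $t\to\infty.$
By Lemma \ref{cpt} every sequence of times tending to infinity has a subsequence along which $L_t$ converges.
The limit is $T$ by Corollary \ref{uniq} (ii)(a).
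\end{proof}

We end with minimal and $J$-minimal Lagrangians.

\begin{thm}\label{KE}
Let $X$ have a $\lambda$-structure with $\lambda\le0.$
Let $\bb_1,\bb_2$ be admissible objects of rank one on closed generic Maslov-zero Lagrangians $L_1,L_2$ graded by $0,$ with $\Lh_1$ connected.
If $\bb_1$ is a direct summand of a finite sum of shifts of $\bb_2,$ then $L_1\subset L_2.$
\end{thm}
\begin{proof}
Otherwise take $L_1',L_2'$ as in Theorem \ref{Ham} (ii).
By (F2) they underlie admissible objects $\bb_1'\cong\bb_1$ and $\bb_2'\cong\bb_2.$
By hypothesis the identity of $\bb_1$ is a sum of composites $\bb_1\to\bb_2\to\bb_1.$
Inserting the isomorphisms we write it as a sum of composites $\bb_1\to\bb_1'\to\bb_2'\to\bb_1.$
This contradicts Corollary \ref{cycle}.
\end{proof}

The restriction to rank one only simplifies the notation.
In higher rank one replaces $H^*(\Lh)$ by cochains with values in $\operatorname{End}E,$ which changes none of the degrees in Lemma \ref{hom} and Corollary \ref{cycle}.

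\begin{proof}[Proof of Theorem \ref{mainKE}]
An object on an embedded Lagrangian is admissible, and is the direct sum of objects on the connected components.
By Theorem \ref{KE} each component of either Lagrangian is contained in the other Lagrangian.
\end{proof}

\begin{proof}[Proof of Corollary \ref{low}]
Let $L$ be a minimal member.
It is orientable and of dimension at most $3,$ hence spin.
For $\beta>0$ the class $\fm^0_\beta\in H^*(L)$ has even degree, and by Lemma \ref{hom} this degree is greater than $2.$
So $\fm^0=0,$ and $0$ is a bounding cochain.
By (F2) any other member of the class underlies an isomorphic object, and Theorem \ref{mainKE} applies.
\end{proof}

\end{document}
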